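\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\Var{\operatorname{Var}}
\def\Per{\operatorname{Per}}
\def\dv{\operatorname{div}}
\def\negl{O(w^\infty)}
\def\eref#1{(\ref{#1})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Hypothesis}{Hypothesis}

\begin{document}
\title{Richardson's law in a frozen three-dimensional Kolmogorov flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stochastic differential equation $dy_t=\sqrt{2\kappa}\,d\omega_t+u(y_t)dt$ in dimension $d\geq 3$. The drift $u$ is a time-independent, divergence-free Gaussian field with $u(0)=0$ and increments of order $|x-x'|^H$, $0<H<1/2$. We prove that beyond the diffusive time scale the mean squared displacement of $y_t$, and its variance in a fixed realization of $u$, are of order $t^{2/(1-H)}$, with constants independent of $\kappa$. For the isotropic Kolmogorov spectrum in three dimensions this is Richardson's $t^3$ law. No separation of scales and no small parameter are assumed. The proof rests on an isoperimetric inequality which says that every set loses mass under the flow, however small $\kappa$ is.
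\end{abstract}

\tableofcontents

\section{Introduction}
A cloud of particles in a turbulent fluid spreads faster as it grows, because larger and stronger eddies begin to act on it. Richardson \cite{Ri} inferred from atmospheric data that a cloud of size $R$ has a diffusivity
\begin{equation}\label{e43}
D_R\propto R^{4/3}.
\end{equation}
Obukhov \cite{Ob} connected this with Kolmogorov's velocity increments $R^{1/3}$. If the increments are of order $R^H$, his dimensional argument gives
\begin{equation}\label{et3}
R(t)^2\propto t^{2/(1-H)},
\end{equation}
which is $t^3$ for $H=1/3$. In the simplest statistical model of this phenomenon, the velocity relative to one particle is replaced by a frozen Gaussian field with the right increments, and a second particle diffuses in that field. Bouchaud and Georges \cite{BG} predicted that \eref{et3} is exact for this model; see also Chaves, Gaw\c{e}dzki, Horvai, Kupiainen and Vergassola \cite{CGHKV}. For $H>0$ the upper bound in \eref{et3} follows from the size of the velocity. The problem is the lower bound, since a steady flow may hold the particle inside an eddy.

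The rigorous theory began with shear flows (Avellaneda and Majda \cite{AM}). Ben Arous and Owhadi \cite{BO} showed, for a shear flow with infinitely many scales, that super-diffusion can be controlled at all large times as a homogenization process that never ends. Their model admits the Kolmogorov spectrum, but then gives $t^{7/3}$ rather than $t^3$, because the motion across the layers remains diffusive. Owhadi \cite{Ow} treated periodic non-shear eddies with large ratios between scales. For isotropic Gaussian fields with $-1<H<0$, Komorowski and Olla \cite{KO} obtained non-matching bounds. Armstrong, Bou-Rabee and Kuusi \cite{ABK} recently proved \eref{et3} when $H$ is sufficiently close to $-1$. They name the case $H=1/3$ as one of the main motivations, and point out that it lies far outside their perturbative range.

More is known when the flow depends on time. Besides the white-in-time Kraichnan model \cite{LR}, there is the fractal homogenization of Armstrong and Vicol \cite{AV}. The $t^3$ law has been proved for a specially designed deterministic flow by Hess-Childs and Rowan \cite{HR}, and for a random flow with rapidly renewed eddies by Fefferman and Mayboroda \cite{FM}. Luongo and Pappalettera \cite{LP} obtained separation estimates for Ornstein--Uhlenbeck flows. For steady continuous random flows there are obstructions. Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM} showed that Richardson dispersion is absent in the plane, and in a class of three-dimensional flows that have first integrals. Colombo, Hess-Childs and Rowan \cite{CHR} proved that trajectories are unique away from the zeros of the field when $H>1/2$, and gave examples of non-uniqueness for $H<1/2$ in dimension $d\geq 4$.

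In this paper we prove \eref{e43} and \eref{et3} for the frozen Gaussian model, for every $d\geq 3$ and $0<H<1/2$. This includes the isotropic three-dimensional Kolmogorov field. The estimates are two-sided, hold at finite times in a typical realization of the flow, and are uniform in the molecular diffusivity. Neither isotropy nor exact self-similarity is needed, and one may add any deterministic flow with the same regularity.

\section{The model}
Fix $d\geq 3$, $0<H<1/2$ and $K_0\geq 1$. For $\kappa>0$ we consider
\begin{equation}\label{sde}
dy_t=\sqrt{2\kappa}\,d\omega_t+u(y_t)\,dt,\qquad u=g+b,
\end{equation}
where $\omega$ is a Brownian motion in $\R^d$. The following two hypotheses are in force throughout.

\begin{Hypothesis}\label{h1}
$g$ is a continuous centered Gaussian vector field with covariance
\begin{equation}\label{cov}
\bE[g_i(x)g_j(x')]=\int_{\R^d}(e^{\mathrm{i}\zeta\cdot x}-1)(e^{-\mathrm{i}\zeta\cdot x'}-1)\Big(\delta_{ij}-\frac{\zeta_i\zeta_j}{|\zeta|^2}\Big)\frac{\mu(\zeta)\,d\zeta}{|\zeta|^{d+2H}},
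\end{equation}
where $\mu$ is even and measurable, and $K_0^{-1}\leq\mu\leq K_0$.
\end{Hypothesis}

\begin{Hypothesis}\label{h2}
$b$ is deterministic and divergence-free, $b(0)=0$, and $|b(x)-b(x')|\leq K_0|x-x'|^H$.
\end{Hypothesis}

The Kolmogorov flow is the case $d=3$, $H=1/3$, $\mu$ constant, $b=0$.

We write $\bP,\bE$ for the law of $u$, and $\P_x,\E_x$ for the law of \eref{sde} started at $x$ when $u$ is fixed. Almost surely $u$ is continuous, divergence-free and of sublinear growth. Hence \eref{sde} has a unique weak solution, its semigroup $P_t$ preserves Lebesgue measure, and the adjoint of $P_t$ is the semigroup for $-u$. We write $B_R=B(0,R)$, and $\tau_R$ for the exit time from $B_R$.

Constants $c,C$ depend only on $d,H,K_0$ and on auxiliary parameters that have been fixed; they never depend on $\kappa$. An event indexed by a small number $w$ holds \emph{with overwhelming probability} (w.o.p.) if its complement has $\bP$-probability at most $C_pw^p$ for every $p$. A quantity bounded in this way is denoted $\negl$. We put $L_w=\ln(1/w)$.

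We shall use only three properties of the field.

\emph{Scaling.} The field $R^{-H}u(R\,\cdot)$ satisfies the same hypotheses, and $R^{-1}y_{R^{1-H}t}$ solves \eref{sde} for this field with diffusivity $\kappa R^{-1-H}$.

\emph{Regularity.} We have $\bE|g(x)-g(x')|^2\leq C|x-x'|^{2H}$. By Dudley's bound and Gaussian concentration \cite{Bo}, $\sup_{B_2}|u|$ has a Gaussian tail, and w.o.p. in $w$
\begin{equation}\label{holder}
|u(x)-u(x')|\leq L_w\,(|x-x'|+w)^H\qquad\text{for all }x,x'\in B_2.
\end{equation}

\emph{Shifts.} Let $\cH$ be the Cameron--Martin space of $g$. By \eref{cov}, every smooth divergence-free field $h$ with compact support in $\R^d\setminus\{0\}$ belongs to $\cH$, and
\begin{equation}\label{cm}
\|h\|_{\cH}^2\leq C\int|\zeta|^{d+2H}|\hat h(\zeta)|^2d\zeta .
\end{equation}

\section{Main results}
\subsection{Richardson's law}
Put $R(t)=t^{1/(1-H)}$ and $t_\kappa=\kappa^{(1-H)/(1+H)}$. The time $t_\kappa$ is the one at which $R(t)$ overtakes the diffusive length $\sqrt{\kappa t}$. Write $\Var_x(y_t)=\E_x|y_t-\E_xy_t|^2$.

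\begin{theorem}\label{t1}
For every $p$ there is $C_p$ such that for all $\kappa>0$, $t\geq t_\kappa$ and $\lambda\geq1$, with $\bP$-probability at least $1-C_p\lambda^{-p}$,
\begin{equation}\label{main}
\lambda^{-1}\,t^{\frac{2}{1-H}}\leq \Var_x(y_t)\leq \E_x|y_t|^2\leq\lambda\, t^{\frac{2}{1-H}}\qquad\text{for all }|x|\leq R(t).
\end{equation}
In particular, for the Kolmogorov flow and $t\geq\sqrt\kappa$,
\begin{equation}
c\,t^3\leq\bE\Var_0(y_t)\leq\bE\,\E_0|y_t|^2\leq C\,t^3 .
\end{equation}
\end{theorem}

The next statement is \eref{e43}, with $D_R=R^2/\E_0[\tau_R]$ of order $R^{1+H}$.

\begin{theorem}\label{t2}
For all $\kappa>0$, $R\geq\kappa^{1/(1+H)}$ and $\lambda\geq 1$, with $\bP$-probability at least $1-C_p\lambda^{-p}$,
\begin{equation}
\lambda^{-1}R^{1-H}\leq\E_0[\tau_R]\leq\sup_{x\in B_R}\E_x[\tau_R]\leq\lambda R^{1-H}.
\end{equation}
\end{theorem}

The law also holds for individual trajectories.

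\begin{theorem}\label{t3}
Fix $\kappa>0$. For almost every $u$, $\P_0$-almost surely, for all large $t$,
\begin{equation}
(\ln t)^{-C}\,t^{\frac1{1-H}}\leq|y_t|\leq(\ln t)^{C}\,t^{\frac1{1-H}}.
\end{equation}
\end{theorem}

\subsection{An isoperimetric inequality for the flow}
The three theorems follow from one estimate. For measurable sets $A,E\subset\R^d$ put
\begin{equation}
D_t(A;E)=\int_E\E_x\big|1_A(y_t)-1_A(x)\big|\,dx,\qquad D_t(A)=D_t(A;\R^d).
\end{equation}
Thus $D_t(A)$ is the mass that $A$ exchanges with its complement in time $t$. With $\Per$ the perimeter, we measure the boundary of $A$ by
\begin{equation}\label{defD}
\cD(A)=\sqrt\kappa\,\Per(A)+\int_0^1D_t(A)\,t^{-5/4}dt .
\end{equation}

\begin{theorem}\label{tiso}
There is an integer $N=N(d,H)\geq 3$ such that for all $0<\kappa\leq1$ and $\lambda\geq1$, with $\bP$-probability at least $1-C_p\lambda^{-p}$,
\begin{equation}\label{iso}
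|A|^{1-1/N}\leq\lambda\,\cD(A)\qquad\text{for every measurable }A\subset B_1 .
\end{equation}
\end{theorem}

Here is the idea. Where the speed is $U$, an eddy of size $w$ is crossed in time $w/U$ and deflects the particle by $w/K$, with $K=U/w^H$. It takes $K^2$ eddies to produce a deflection $w$, while the velocity keeps its direction over $K^{1/H}$ eddies. For $H<1/2$ the small eddies therefore have time to act as a noise. This sweeping heuristic is well known \cite{CGHKV,TD,EB,CHR}.

The difficulty is that $A$ may be chosen after seeing the flow, so that the eddies are not independent of it. We show that if $A$ exchanges little mass, then it can be reconstructed from a finite family of trajectories and a short code. On the other hand, along well separated trajectories a cheap incompressible shift of $g$ can imitate a \emph{compressible} drift. By time reversal this makes it very unlikely that new trajectories respect a given reconstructed set. That probability is small enough to be summed over all codes. Finally, the regions where the speed is too low for this argument are shown not to disconnect space.

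The use of time reversal is an exponential and averaged form of the decomposition of Lyons and Zheng \cite{LZ}, and is related to the fluctuation-response inequalities of \cite{DS}. The coding is in the spirit of the Peierls argument and of sample compression \cite{LW}. The passage from \eref{iso} to Green functions is the classical one of Maz'ya and Stampacchia \cite{St}.

\subsection{Physical interpretation}
The origin stands for a reference particle, $u(x)$ for the relative velocity at separation $x$, and $y_t$ for the separation. Theorem \ref{t1} has a second meaning which does not depend on this reading. Two independent tracers released at $x$ in the same flow have mean squared distance $2\Var_x(y_t)$. They therefore separate according to \eref{et3} once $t\geq\max(t_\kappa,|x|^{1-H})$, at a rate which survives the limit $\kappa\to0$. No claim is made for shorter times, when sweeping is expected to produce a different law \cite{TD}.

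The self-similar shear flows of \cite{BO} whose stream function has exponent $1+H$ satisfy Hypothesis \ref{h2}. Thus an arbitrarily weak isotropic Gaussian component with the same spectrum changes the law $t^{7/3}$ of their Kolmogorov shear flow into $t^3$.

\subsection{Remark: the range of the results}
Theorem \ref{tiso} fails for $d=2$. There the superlevel sets of the stream function around a local maximum are invariant under the flow, and leak only through $\kappa$; see also \cite{BBDM}. Both $d\geq3$ and $H<1/2$ are essential in Section \ref{scost}. Our method does not decide whether \eref{et3} holds for $H\geq 1/2$, or for the exponents $H\leq0$ not covered by \cite{ABK}. It also does not show that $t^{-2/(1-H)}\bE\,\E_0|y_t|^2$ converges.

\section{Proofs of Theorems \ref{t1}, \ref{t2} and \ref{t3}}
In this section we assume Theorem \ref{tiso}.

\subsection{Control of the Green operator}
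\begin{lemma}\label{lgreen}
If \eref{iso} holds, then for all $x\in B_1$ and all measurable $E$,
\begin{equation}\label{green}
\E_x[\tau_1]\leq C\lambda^2,\qquad \int_0^\infty s^{N-1}\,\P_x[y_s\in E,\ s<\tau_1]\,ds\leq C\lambda^{2N}|E| .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the Green operator of $\kappa\Delta+u\cdot\nabla$ in $B_1$ with Dirichlet conditions. Let $\psi\geq0$ be bounded, and let $\phi=G\psi$, which lies in $W^{2,p}(B_1)$ for all finite $p$. For $\theta>0$ put
\[
A_\theta=\{\phi>\theta\},\qquad f=(\phi-\theta)_+,\qquad \mathcal E=\|f\|_2\|\psi1_{A_\theta}\|_2,
\]
with $f$ extended by zero. Testing the equation against $f$ gives $\kappa\|\nabla f\|_2^2\leq \mathcal E$. The It\^o--Krylov formula, applied to smooth convex approximations of $(\phi-\theta)_+$, gives $f-P_tf\leq\int_0^tP_s(\psi1_{A_\theta})ds$. Therefore
\[
\int\E_x|f(y_t)-f(x)|^2dx=2\langle f,f-P_tf\rangle\leq2t\,\mathcal E .
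\]
By the coarea formula and the Cauchy--Schwarz inequality,
\[
\begin{split}
\int_0^\infty\cD(\{f^2>s\})ds&=\sqrt\kappa\,\|\nabla f^2\|_1+\int_0^1\!\!\int\E_x|f^2(y_t)-f^2(x)|\,dx\,\frac{dt}{t^{5/4}}\\
&\leq C\|f\|_2\,\mathcal E^{1/2}.
\end{split}
\]
The sets $\{f^2>s\}$ lie in $A_\theta$, so \eref{iso} yields $\|f\|_2^2\leq C\lambda|A_\theta|^{1/N}\|f\|_2\,\mathcal E^{1/2}$. Hence, for $\theta'>\theta$,
\[
(\theta'-\theta)|A_{\theta'}|^{1/2}\leq\|f\|_2\leq C\lambda^2|A_\theta|^{2/N}\|\psi1_{A_\theta}\|_2\leq C\lambda^2\|\psi\|_N\,|A_\theta|^{1/2+1/N}.
\]
Stampacchia's iteration \cite[Lemme 4.1]{St} gives $\|G\psi\|_\infty\leq C\lambda^2\|\psi\|_N$. Taking $\psi=1$ proves the first bound.

Since $D_t(A)=2|A|-2\langle1_A,P_t1_A\rangle$, inequality \eref{iso} also holds for $-u$. By duality $G$ maps $L^1$ to $L^{N/(N-1)}$ with norm at most $C\lambda^2$. By interpolation it maps $L^{N/j}$ to $L^{N/(j-1)}$ with the same bound, for $1\leq j\leq N$. Thus $\|G^N1_E\|_\infty\leq C\lambda^{2N}|E|$, which is the second bound.
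\end{proof}

\subsection{Control of the displacement}
For Theorem \ref{t2}, scale to $R=1$ and $\kappa\leq 1$. The upper bound follows from Lemma \ref{lgreen}, and the lower bound from $\E_0[\tau_1]\geq c/(1+\sup_{B_1}|u|)$.

Now let $t\geq t_\kappa$, let $\lambda$ be large, and take $\lambda R(t)$ as the unit of length. The time $t$ becomes $t_\lambda=\lambda^{H-1}\in[\lambda^{-1},\lambda^{-1/2}]$, the diffusivity is at most $1$, and the starting point satisfies $|x|\leq1/\lambda$. Let $\mathcal A(t,\lambda)$ be the event that, in these units, \eref{iso} holds and $\sup_{B_1}|u|\leq\lambda^{1/4}$. Its probability is at least $1-C_p\lambda^{-p}$.

On this event $\P_x[\tau_{1/2}\leq2t_\lambda]\leq Ce^{-c\sqrt\lambda}$. Let $z\in\R^d$, $\varepsilon=\lambda^{-3N}$, and let $T$ be the first time in $[t_\lambda,\tau_{1/2})$ at which $|y_T-z|\leq\varepsilon$. After $T$ the path stays within $\varepsilon$ of $y_T$ for a time $c\varepsilon^2$ with probability at least $1/2$. So \eref{green} gives
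\[
\varepsilon^2\,t_\lambda^{N-1}\,\P_x[T<\infty]\leq C\lambda^{2N}\varepsilon^d ,
\]
and $\P_x[T<\infty]\leq C/\lambda$ because $d\geq3$. In the original units we have shown that on $\mathcal A(t,\lambda)$, for all $|x|\leq R(t)$ and all $z$,
\begin{align}
\P_x\Big[\sup_{s\leq2t}|y_s|\geq\lambda R(t)\Big]&\leq Ce^{-c\sqrt\lambda},\label{up}\\
\P_x\Big[\inf_{t\leq s\leq2t}|y_s-z|\leq\lambda^{-3N}R(t)\Big]&\leq C/\lambda .\label{low}
\end{align}
On $\bigcap_{j\geq0}\mathcal A(t,2^j\lambda)$, \eref{up} gives $\E_x|y_t|^2\leq C\lambda^2R(t)^2$, and \eref{low} with $z=\E_xy_t$ gives $\Var_x(y_t)\geq\frac12\lambda^{-6N}R(t)^2$. Since $p$ is arbitrary, Theorem \ref{t1} follows after renaming $\lambda$. Theorem \ref{t3} follows from \eref{up} and \eref{low} by the Borel--Cantelli lemma, with $t=2^j$, $\lambda=j^2$ and $z=0$.

\section{Proof of Theorem \ref{tiso}}
\subsection{Distinction between \emph{swept} and \emph{stagnant} regions}
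For dyadic $r$, an $r$-cube is a half-open cube of the grid $r\Z^d$. The cube concentric with $Q$ and $n$ times larger is written $nQ$. Given $A$, let $f=1_A$, and let $f_Q\in\{0,1\}$ be a value taken by $f$ on at least half of $Q$. Put
\[
o(Q)=\min\big(|3Q\cap A|,|3Q\setminus A|\big),\qquad O_r(E)=\sum_{Q\cap E\neq\emptyset}o(Q),
\]
where the sum is over $r$-cubes. We record three facts. The second follows from the definitions by distinguishing whether or not $f_Q$ is the majority value in $3Q$. The third is the Poincar\'e inequality in $BV$.
\begin{gather}
o(Q)\geq|Q|/2\quad\text{if an $r$-cube $Q'$ touches the $r$-cube $Q$ and }f_{Q'}\neq f_Q,\label{o1}\\
\int_{3Q}|f-f_Q|\leq C\,o(Q),\label{o2}\\
O_r(\R^d)\leq Cr\Per(A).\label{o3}
\end{gather}

Fix $\vartheta=\vartheta(H)$ with $2<\vartheta<1/H$, and put
\[
\beta=(\vartheta-2)/4,\qquad a=(1-H\vartheta)/8 .
\]
The first proposition below is proved in Section \ref{siter}, and the second in Section \ref{sstag}.

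\begin{proposition}\label{pfast}
Fix $\epsilon>0$. W.o.p. in the dyadic number $\sigma$, every measurable $A\subset B_1$ satisfies
\begin{equation}
O_\sigma\big(\{x\in B_{3/2}:|u(x)|\geq\sigma^{H-\epsilon}\}\big)\leq\sigma^a\,\cD(A)+\sigma^{d+1}.
\end{equation}
\end{proposition}

\begin{proposition}\label{pslow}
Fix $\epsilon,c_1>0$. W.o.p. in the dyadic number $r$, for every $r$-cube $Q$ with $5Q\subset B_{3/2}$, the set $\{x\in5Q:|u(x)|>r^{H+\epsilon}\}$ has a connected component that covers all but a fraction $c_1$ of $3Q$.
\end{proposition}

Let us deduce Theorem \ref{tiso}. Take $c_1=6^{-d}/4$. Call a cube $Q$ \emph{mixed} if $o(Q)\geq2c_1|3Q|$, and let $n_r$ be the number of mixed $r$-cubes. Let $\sigma$ be dyadic and of order $r^{1+a/(2d)}$, and choose $\epsilon$ so small that $r^{H+\epsilon}\geq\sigma^{H-\epsilon}$ for small $r$. W.o.p. in the dyadic number $r_0$, both propositions hold for all dyadic $r\leq r_0$.

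Let $Q$ be a mixed $r$-cube, and consider the $\sigma$-cubes $q$ that meet the component given by Proposition \ref{pslow}. One of them has $o(q)\geq c\sigma^d$. Otherwise they would all have the same value $f_q$, by \eref{o1} and connectedness. By \eref{o2}, $f$ would then differ from this value on a fraction at most $c_1+Cc<2c_1$ of $3Q$. Consequently Proposition \ref{pfast} gives $n_r\sigma^d\leq C\sigma^a\cD(A)+C\sigma^{d+1}$. As $n_r$ is an integer the last term can be dropped, and
\begin{equation}\label{mixed}
n_r\,r^d\leq Cr^{a/2}\,\cD(A)\qquad\text{for all dyadic }r\leq r_0 .
\end{equation}

Call an axis-parallel cube \emph{balanced} if $A$ fills exactly half of it. If its side is in $(r/2,r]$, then the $r$-cube containing its center is mixed. Suppose first that $A$ fills at most half of every axis-parallel cube of side $r_0$. By Lebesgue's density theorem and continuity, almost every point of $A$ is the center of a balanced cube of side at most $\min(r_0,(2|A|)^{1/d})$. Summing \eref{mixed} gives $|A|\leq C|A|^{a/(2d)}\cD(A)$. In the opposite case, translating a cube away from $B_1$ produces a balanced cube of side $r_0$, and \eref{mixed} gives $r_0^d\leq C\cD(A)$. In both cases \eref{iso} holds with $N=\lceil2d/a\rceil$ and $\lambda=Cr_0^{-d}$. This proves Theorem \ref{tiso}.

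\subsection{Descent through the scales: proof of Proposition \ref{pfast}}\label{siter}
To a length $w$ and a speed $U$ we associate
\begin{equation}\label{scales}
K=U/w^H,\qquad \ell=wK^{\vartheta}=w^{1-H\vartheta}U^{\vartheta},\qquad t=\ell/U .
\end{equation}
Let $c_0=1/(40\sqrt d)$, $C_1=200\sqrt d$ and $C_0=20\sqrt d\,C_1$. The next estimate compares the oscillation of $A$ at two scales. It is the core of the paper and is proved in Section \ref{sstep}.

\begin{proposition}\label{pstep}
Fix $\epsilon>0$. Let $w\leq\sigma$ be dyadic, and let $U$ satisfy
\begin{equation}\label{cond}
K\geq w^{-\epsilon},\qquad U\leq L_w^2,\qquad\kappa U\leq w^{1+2H},\qquad\sigma\leq wK^\beta .
\end{equation}
Let $x_0\in B_{7/4}$, $B^+=B(x_0,C_0\ell)$, and let $v\in\R^d$ with $U/4\leq|v|\leq4U$. The following holds w.o.p. in $w$, uniformly in these data. If
\begin{equation}\label{sweep}
|u-v|\leq c_0U\quad\text{on }B^+,
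\end{equation}
then every measurable $A$ satisfies $O_\sigma(B(x_0,\ell))\leq L_w^4\,\cR+w^{3d}$, where
\begin{equation}
\cR=O_w(B^+)+D_t(A;B^+)+\frac1t\int_0^{C_1t}D_s(A;B^+)\,ds .
\end{equation}
\end{proposition}

To prove Proposition \ref{pfast} we may assume $\epsilon<H$. By \eref{holder}, the set in its statement is covered by $O(L_\sigma)$ sets
\[
\Omega_0=\{x\in B_{3/2}:U\leq|u(x)|<2U\},\qquad U\text{ dyadic},\quad\tfrac12\sigma^{H-\epsilon}\leq U\leq L_\sigma^2 .
\]
Fix such a $U$. Let $\delta=\min(\epsilon\beta/2,(1-2H)/4)$ and $w_0=\sigma$, and let $w_{j+1}$ be the smallest dyadic number not less than $w_j^{1+\delta}$. Define $K_j,\ell_j,t_j$ by \eref{scales}. Let $j_*\geq0$ be the first index with $w_{j_*+1}^{1+2H}<\kappa U$. For $1\leq j\leq j_*$, the pair $(w,\sigma)=(w_j,w_{j-1})$ satisfies \eref{cond} with $\epsilon/2$ in place of $\epsilon$.

Let $\Omega_j$ be the $2C_0\ell_j$-neighborhood of $\Omega_{j-1}$. All these sets lie within $4C_0\ell_1$ of $\Omega_0$. By \eref{holder}, the oscillation of $u$ over a distance $4C_0\ell_j$ is at most $CL_{w_j}K_j^{H\vartheta-1}U$, which is less than $c_0U/2$ for small $\sigma$. Hence $U/2\leq|u|\leq3U$ on every $\Omega_j$.

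Take the points $x_0$ of a fixed grid of mesh $\ell_j/\sqrt d$ that lie within $\ell_j$ of $\Omega_{j-1}$. For each of them \eref{sweep} holds for some $v$ in a fixed finite $c_0U/2$-net. The balls $B(x_0,\ell_j)$ cover $\Omega_{j-1}$. The balls $B^+$ lie in $\Omega_j$, have bounded overlap, and number at most $Cw_j^{-d}$. The function $t\mapsto D_t(A)$ is subadditive, so
\[
D_t(A)\leq\frac2t\int_0^{C_1t}D_s(A)\,ds\leq Ct^{1/4}\cD(A)\qquad\text{when }C_1t\leq1 .
\]
Summing Proposition \ref{pstep} over $x_0$, we obtain w.o.p. in $\sigma$, for all $A$ and all $1\leq j\leq j_*$,
\begin{equation}\label{rec}
O_{w_{j-1}}(\Omega_{j-1})\leq L_{w_j}^5\Big(O_{w_j}(\Omega_j)+t_j^{1/4}\cD(A)+w_j^{2d}\Big).
\end{equation}
Here $t_j^{1/4}\leq L_{w_j}^C\,w_j^{2a}$. At the last scale we use molecular diffusion. By \eref{o3} and the definition of $j_*$,
\[
O_{w_{j_*}}(\R^d)\leq Cw_{j_*}\kappa^{-1/2}\cD(A)\leq CU^{1/2}w_{j_*}^{1-(1+\delta)(1/2+H)}\cD(A)\leq CL_\sigma\, w_{j_*}^{2a}\,\cD(A).
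\]
The numbers $L_{w_j}$ grow geometrically, so $\prod_{i\leq j}L_{w_i}^5=w_j^{-o(1)}$ as $\sigma\to0$, uniformly in $j$. Iterating \eref{rec} therefore gives
\[
O_\sigma(\Omega_0)\leq\sum_{j=0}^{j_*}w_j^{-o(1)}\big(w_j^{2a}\,\cD(A)+w_j^{2d}\big).
\]
Summing over $U$ proves Proposition \ref{pfast}.

\subsection{One step of the descent: proof of Proposition \ref{pstep}}\label{sstep}
We take $w$ small, so that $\sigma\ll\ell\ll1$. Write $L=L_w$ and $B(s)=B(x_0,s\ell)$. After permuting and reflecting the axes we may assume $v_1\geq|v|/\sqrt d$.

We need an invariant probability measure, so we first move to a torus. Let $\chi$ be a smooth cutoff equal to $1$ on $B_2$ and supported in $B_3$. Let $\mathcal B$ be Bogovski\u{\i}'s operator on the annulus $B_3\setminus\bar B_2$: a linear right inverse of the divergence, bounded from mean-zero functions in $L^p$ to $W_0^{1,p}$, where we take $p>d$ \cite[Section III.3]{Ga}. The field $\tilde u=\chi u-\mathcal B(u\cdot\nabla\chi)$ is continuous, divergence-free, supported in $\bar B_3$ and equal to $u$ on $B_2$. Adding to $u$ a divergence-free $h$ supported in $B_2$ adds $h$ to $\tilde u$.

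In Sections \ref{sstep}--\ref{scost} all particles move with drift $\tilde u$ on the torus $(\R/8\Z)^d$. They are independent given $u$, and $\E$ is the expectation over all of them given $u$. The constructions make sense for every $u$. The estimates, except Lemma \ref{lrev}, assume \eref{sweep}.

\subsubsection{Straight paths}
Let $\eta\leq w$ be the dyadic number with $\eta^{1+2H}\leq\kappa U<(2\eta)^{1+2H}$. Call a path of duration at most $C_1t$ \emph{quiet} if its Brownian motion satisfies
\[
\sqrt{2\kappa}\,|\omega_s-\omega_{s'}|\leq c_0(U|s-s'|+\eta)\qquad\text{for all }s,s'.
\]
Cut time into intervals of length $\eta/U$. Since $U\eta/\kappa\geq cK^2(w/\eta)^{2H}$, a path fails to be quiet with probability at most
\[
CK^\vartheta(w/\eta)\exp\big(-cK^2(w/\eta)^{2H}\big)=\negl .
\]
A quiet path that meets $B(C_0/2)$ lies entirely in $B^+$ and is \emph{straight}, meaning that
\[
|y_s-y_{s'}-(s-s')v|\leq2c_0(U|s-s'|+\eta).
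\]
The same holds for the adjoint diffusion, with $-v$. For $s\geq\eta$, a straight path has the following two properties.
\begin{itemize}
\item[(P1)] It moves by less than $s/4$ in any time interval of length $cs/U$.
\item[(P2)] If $n$ is a unit vector with $v\cdot n\geq|v|/\sqrt d$, the times at which it lies in a given slab of width $s$ orthogonal to $n$ are contained in an interval of length $Cs/U$.
\end{itemize}
The number of particles below, and every random variable whose expectation is estimated other than the cost $I$, are bounded by a power of $1/w$. Paths that are not quiet thus contribute only $\negl$. For the same reason the passage to the torus changes $D_s(A;E)$, for $E\subset B(C_0/2)$ and $s\leq C_1t$, by $\negl$.

\subsubsection{Reconstruction of $A$ from one cross-section}
The \emph{target} cubes are the $w$-cubes meeting $B(9)$. Consider the $w$-cubes contained in the box
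\[
-11\ell\leq(x-x_0)_1\leq-10\ell,\qquad|(x-x_0)_i|\leq5C_1\ell\quad(i\geq2).
\]
A \emph{layer} consists of those with a given first coordinate. There are at least $\ell/(2w)$ layers. A quiet adjoint path started in a target cube crosses all of them before time $C_1t$.

Given a layer $\Lambda$, release $M=\lceil L^2\rceil$ particles, called \emph{guides}, from uniform positions in each of its cubes, and run them for time $C_1t$. Their total expected occupation density at $x$ is $Mw^{-d}$ times the expected time that the adjoint path from $x$ spends in $\Lambda$. By (P1) and (P2) this density is
\begin{equation}\label{dens}
\leq CMw^{1-d}/U\ \text{ everywhere},\qquad\geq cMw^{1-d}/U\ \text{ on the target cubes}.
\end{equation}
Using (P1) and (P2) again, the expected number of guides that visit a given $w$-cube is at most $CM$, and at least $cM$ for a target cube. By Chernoff's bound, except with probability $\negl$,
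\begin{equation}\label{cover}
\begin{gathered}
\text{every target cube is visited by a guide,}\\
\text{and no $w$-cube is visited by more than $CM$ guides.}
\end{gathered}
\end{equation}

Let $\gamma$ be a coloring of the cubes of $\Lambda$ by $0$ and $1$. Let $m(\gamma)$ be the number of pairs of cubes of $\Lambda$ that share a face and have different colors. These pairs determine $\gamma$ up to exchanging the colors, so
\begin{equation}\label{count}
\#\{\gamma:m(\gamma)=m\}\leq w^{-Cm}\qquad(m\geq1).
\end{equation}
Give each guide the color of its starting cube. Define $F$ on each visited target cube as the color of the first guide, in a fixed enumeration, that visits it, and put $F=0$ elsewhere. The function $F$ depends only on $\gamma$ and the paths of the guides. Put
\[
k=\lceil w^{1-d}/\ell\rceil .
\]

\begin{lemma}\label{lrec}
For every $A$ there are a layer $\Lambda$ and a coloring $\gamma$ such that
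\begin{equation}\label{recon}
m(\gamma)\leq Ck\cR,\qquad\E\int_{B(9)}|f-F|\leq CM\cR+\negl .
\end{equation}
\end{lemma}

\begin{proof}
By averaging over the layers, choose $\Lambda$ with
\begin{equation}\label{layer}
O_w(\Lambda)+\frac1t\int_0^{C_1t}D_s(A;\Lambda)\,ds\leq\frac{2w}\ell\,\cR ,
\end{equation}
and give each cube $q$ of $\Lambda$ the color $f_q$. By \eref{o1}, $m(\gamma)\leq Cw^{-d}O_w(\Lambda)\leq Ck\cR$.

Call a target cube $q$ \emph{wrong} if it is visited by a straight guide $Y$ whose color $\gamma_Y$ differs from $f_q$. By (P1) this guide spends a time at least $cw/U$ in $3q$, and during that time $|\gamma_Y-f(Y_s)|+|f(Y_s)-f_q|\geq1$. The number of wrong cubes is thus at most
\[
\frac{CU}w\sum_Y\int_0^{C_1t}\Big(|\gamma_Y-f(Y_s)|+\sum_{q\text{ target}}1_{3q}(Y_s)\,|f(Y_s)-f_q|\Big)ds .
\]
In the first term insert $f(Y_0)$ and use \eref{o2} and \eref{layer}. In the second use \eref{dens} and \eref{o2}. Each has expectation at most $CMw^{-d}\cR+\negl$. If the guides are straight and \eref{cover} holds, then $F=f_q$ on every target cube $q$ that is not wrong. A last use of \eref{o2} gives \eref{recon}.
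\end{proof}

\subsubsection{Testing the reconstruction against new particles}
Call $z\in w\Z^d\setminus\{0\}$ \emph{admissible} if $|z|\leq20\sqrt d\,\sigma$ and $|z\cdot v|\leq|z||v|/\sqrt2$. For such $z$ put
\[
S(z)=w^d\,\#\{w\text{-cubes }q\subset B(2):F(q)\neq F(q+z)\}.
\]
Let $z_0\in w\Z^d$ be a nearest point to a vector of length $16\sqrt d\,\sigma$ orthogonal to $v$. Every $z\in w\Z^d$ with $|z|_\infty\leq3\sigma$ is the sum of the admissible vectors $z+z_0$ and $-z_0$. Moreover $o(Q)\leq|3Q|^{-1}\int_{3Q}\int_{3Q}|f(x)-f(x')|\,dx\,dx'$. Replacing $f$ by $F$ and summing over $\sigma$-cubes, we get
\begin{equation}\label{reduce}
O_\sigma(B(1))\leq C\,\E\int_{B(9)}|f-F|+C\max_{z\text{ admissible}}\E S(z).
\end{equation}

Fix a layer, a coloring and an admissible $z$, and write $S=S(z)$. For each $w$-cube $q$ let $\varphi_q$ be a rescaled copy of a fixed smooth bump, supported in $q$ and of integral $w^d$. Define
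\begin{equation}\label{defV}
\psi=\sum_{q\subset B(2)}\big(F(q)-F(q+z)\big)\varphi_q,\qquad V(x)=\frac zt\int_0^1\psi(x-sz)\,ds .
\end{equation}
The field $V$ is smooth and supported in $B(3)$, and $t\dv V=\psi-\psi(\cdot-z)$. Hence
\begin{equation}\label{divV}
t\,|\dv V|\leq C,\qquad t\int F\dv V=S .
\end{equation}

Now release $k$ \emph{test particles} $X^1,\dots,X^k$ from uniform positions on the torus, and run them for time $t$. Put
\[
\varepsilon_i=F(X^i_0)F(X^i_t),\qquad\Sigma=\sum_i\varepsilon_i\int_0^t\dv V(X^i_s)\,ds .
\]
Let $J$ be the set of $i$ such that $X^i$ meets $B(3)$ and $F(X_0^i)\neq F(X_t^i)$. The \emph{cost} of imitating the drifts $\varepsilon_iV$ by a shift of the field is
\begin{equation}\label{defI}
I=\inf_h\Big\{\frac12\|h\|_{\cH}^2+\frac1{4\kappa}\sum_i\int_0^t|\varepsilon_iV-h|^2(X^i_s)\,ds+\frac1{4\kappa}\sum_Y\int_0^{C_1t}|h|^2(Y_s)\,ds\Big\}.
\end{equation}
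Here $h$ ranges over the smooth divergence-free fields with compact support in $B_2\setminus\{0\}$, and $Y$ over the guides. Let $\cG$ be the event that all guides and test particles are quiet and \eref{cover} holds. The next two lemmas are proved in Sections \ref{srev} and \ref{scost}.

\begin{lemma}\label{lrev}
Let $\Xi=\frac12\Sigma-I-|J|\ln k$. For every fixed layer, coloring and admissible $z$, we have $\bE\,\E[e^{\Xi}]\leq e$.
\end{lemma}

\begin{lemma}\label{lcost}
If \eref{sweep} holds, then $\E[I1_{\cG}]\leq CMK^{-2\beta}\,k\,\E S$.
\end{lemma}

By Lemma \ref{lrev}, Markov's inequality and \eref{count}, w.o.p.
\begin{equation}\label{allcodes}
\E[e^{\Xi}]\leq e^{m(\gamma)L^2}\quad\text{for all layers, all admissible $z$ and all $\gamma$ with }m(\gamma)\geq1 .
\end{equation}
This event does not refer to $A$. Assume that it holds, together with \eref{sweep}. Given $A$, take $\Lambda$ and $\gamma$ from Lemma \ref{lrec}. If $m(\gamma)=0$, then $\E S=\negl$ by \eref{cover}. Otherwise Jensen's inequality gives
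\begin{equation}\label{jensen}
\E[\Xi1_{\cG}]\leq\ln\big(1+\E[e^\Xi]\big)\leq2m(\gamma)L^2\leq CL^2k\cR .
\end{equation}

A quiet test particle that meets $B(3)$ stays in $B(9)$. Its position at each time is uniform and independent of the guides. Comparing $F$ with $f$ and using \eref{recon}, we find for $s\leq t$
\[
\E\big[1_{\{X^i\text{ meets }B(3)\}}|F(X^i_0)-F(X^i_s)|\big]\leq CM\cR+D_s(A;B^+)+\negl .
\]
Also $|\varepsilon_i-F(X^i_s)|\leq|F(X_0^i)-F(X^i_s)|+|F(X_0^i)-F(X^i_t)|$. With \eref{divV} this yields
\[
\E|J|\leq CMk\cR+\negl,\qquad\E[\Sigma1_{\cG}]\geq8^{-d}k\,\E S-CMk\cR-\negl .
\]
Inserting these bounds and Lemma \ref{lcost} in \eref{jensen} gives
\[
\big(\tfrac12\,8^{-d}-CMK^{-2\beta}\big)\,\E S\leq CL^3\cR+\negl .
\]
Since $K\geq w^{-\epsilon}$, the bracket is bounded below for small $w$. Together with \eref{reduce} and \eref{recon}, this proves Proposition \ref{pstep}.

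\subsection{Time reversal: proof of Lemma \ref{lrev}}\label{srev}
Let $\mathbb W$ be the joint law of the guides and test particles when the drift is zero. For a bounded drift $\mathsf a$ the Girsanov density of one path is
\[
Z_{\mathsf a}(X)=\exp\Big(\frac1{2\kappa}\int \mathsf a(X_s)\cdot dX_s-\frac1{4\kappa}\int|\mathsf a(X_s)|^2ds\Big).
\]
Let $\hat X_s=X_{t-s}$. Under $\mathbb W$ the law of a test particle is invariant under $X\mapsto\hat X$. For a smooth field $W$ we have, almost everywhere,
\begin{align}
\sqrt{Z_{\tilde u+W}(X)Z_{\tilde u-W}(X)}&=Z_{\tilde u}(X)\exp\Big(-\frac1{4\kappa}\int|W(X_s)|^2ds\Big),\label{z1}\\
Z_{-\tilde u-W}(\hat X)&=Z_{\tilde u+W}(X)\exp\Big(\int_0^t\dv W(X_s)\,ds\Big).\label{z2}
\end{align}
The first identity is algebra. For the second, write the It\^o integrals as Stratonovich integrals, which change sign under reversal. This proves it when $\tilde u$ is smooth and divergence-free, and the continuous case follows by mollification.

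For $\alpha\in\{-1,0,1\}^k$ define a function of the paths by
\[
\bar Z(\alpha)=\bE\Big[\prod_YZ_{\tilde u}(Y)\prod_iZ_{\tilde u+\alpha_iV}(X^i)\Big].
\]
Recall that $V$ is a function of the guides only. Under $\bE\,\E$ the paths have the law $\bar Z(0)\,\mathbb W$.

Fix $\alpha$ and a field $h$ as in \eref{defI}. The Cameron--Martin formula \cite{Bo} states that
\[
\bE[\Phi(u)]=\bE\big[\Phi(u\mp h)\,e^{\pm h^*-\|h\|_{\cH}^2/2}\big],
\]
where $h^*$ is the Gaussian variable associated with $h$. Apply it to $\bar Z(\alpha)$ with the upper signs and to $\bar Z(-\alpha)$ with the lower signs. The Cauchy--Schwarz inequality and \eref{z1} then show that $\sqrt{\bar Z(\alpha)\bar Z(-\alpha)}\geq e^{-I(\alpha,h)}\bar Z(0)$, where $I(\alpha,h)$ is the expression in braces in \eref{defI} with $\alpha$ in place of $\varepsilon$. There are finitely many $\alpha$, and by \eref{cm} the infimum in \eref{defI} may be taken over a countable set. So, $\mathbb W$-almost everywhere,
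\begin{equation}\label{hell}
\sqrt{\bar Z(\varepsilon)\bar Z(-\varepsilon)}\geq e^{-I}\bar Z(0).
\end{equation}

Fix $J_0\subset\{1,\dots,k\}$, and put
\[
\alpha_i=F(X_0^i)1_{i\notin J_0},\qquad\alpha_i'=F(X_t^i)1_{i\notin J_0},\qquad \Sigma'=\sum_i\alpha_i'\int_0^t\dv V(X^i_s)\,ds .
\]
Given the guides, $\alpha$ depends only on the initial points of the test particles. Integrating over the test particles first, we get $\int\bar Z(-\alpha)\,d\mathbb W=1$. Likewise $\alpha'$ depends only on the initial points of the reversed paths, so \eref{z2} gives $\int e^{\Sigma'}\bar Z(\alpha')\,d\mathbb W=1$.

On the event $\{J=J_0\}$ we have $\alpha_i=\alpha_i'=\varepsilon_i$ for every particle that meets $B(3)$. The coefficients of the other particles play no role, since $V$ vanishes along them. By \eref{hell} and the Cauchy--Schwarz inequality,
\[
\bE\,\E\big[e^{\Sigma/2-I}1_{\{J=J_0\}}\big]\leq\int\sqrt{e^{\Sigma'}\bar Z(\alpha')\,\bar Z(-\alpha)}\,d\mathbb W\leq1 .
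\]
Finally $\sum_{J_0}k^{-|J_0|}=(1+1/k)^k\leq e$, which proves the lemma.

\subsection{Imitation of a compressible drift: proof of Lemma \ref{lcost}}\label{scost}
Write $V=\phi\,\hat z$ with $\hat z=z/|z|$. Let $n$ be the unit vector along the projection of $v$ on $z^\perp$. As $z$ is admissible, $v\cdot n\geq|v|/\sqrt2$, and (P2) applies to $n$. Write $x^\perp$ for the projection of $x$ on $n^\perp$.

The space $n^\perp$ contains $\hat z$ and has dimension $d-1\geq2$. It therefore carries a smooth divergence-free field $\Psi$, tangent to $n^\perp$, supported in the unit ball and equal to $\hat z$ on the ball of radius $1/2$. Any field of the form $\theta(x\cdot n)\Psi((x-p)^\perp/\rho)$ is divergence-free in $\R^d$. On the event $\cG$ we build $h$ from such fields.

\emph{Construction.} For dyadic $s\in[\eta,2w]$, let $(\chi_{s,j})_{j\in\Z}$ be a smooth partition of unity in the variable $x\cdot n$, obtained by rescaling a fixed one, with $\chi_{s,j}$ supported in the slab $\{|x\cdot n-js|<s\}$. By (P2) there is $C_2\geq1$ such that the part of a straight path in this slab has diameter at most $C_2s$.

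Consider the test particles that meet $B(4)$; they are straight. If $X^i$ meets the slab $(s,j)$, choose a point $p_{i,s,j}$ of $X^i$ in it. Call $(i,s,j)$ \emph{free} if $s\leq w$ and no other test particle or guide ever comes within $20C_2s$ of $p_{i,s,j}$. Put
\[
\phi_{i,s,j}=\varepsilon_i\,\phi(p_{i,s,j})\ \text{ if $(i,s,j)$ is free},\qquad\phi_{i,s,j}=0\ \text{ otherwise}.
\]
For dyadic $s\in[\eta,w]$ define
\begin{equation}\label{defh}
h_s(x)=\sum_{i,j,j'}\chi_{s,j}(x)\,\chi_{2s,j'}(x)\,\big(\phi_{i,s,j}-\phi_{i,2s,j'}\big)\,\Psi\Big(\frac{(x-p_{i,s,j})^\perp}{2C_2s}\Big),
\end{equation}
where the sum is over the triples for which $X^i$ meets the intersection of the two slabs. Let $h=\sum_sh_s$. This field is smooth, divergence-free and supported in $B(4)$. By \eref{sweep} and $u(0)=0$, its support avoids the origin.

Each term of \eref{defh} is supported within $4C_2s$ of $p_{i,s,j}$, and $|p_{i,s,j}-p_{i,2s,j'}|\leq3C_2s$. If the term is nonzero then one of its two triples is free, so no other path comes within $20C_2s$ of $p_{i,s,j}$. Hence the term vanishes on all other paths, and the nonzero terms of $h_s$ have bounded overlap. On $X^i$ itself the factor $\Psi$ equals $\hat z$. The sum over $s$ telescopes, and we obtain
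\begin{equation}\label{tele}
h=\hat z\sum_j\chi_{\eta,j}\,\phi_{i,\eta,j}\ \text{ along }X^i,\qquad h=0\ \text{ along the guides}.
\end{equation}

\emph{Bound for given paths.} Let $C_3$ be a large constant. On each $w$-cube $q$, let $V^*$ be the supremum of $|V|+w|\nabla V|$ over the $C_3w$-neighborhood of $q$. By \eref{defV} and Minkowski's inequality,
\begin{equation}\label{vstar}
\int(V^*)^2\leq C\sigma^2t^{-2}S .
\end{equation}
Let $E_{i,s}$ be the $C_3s$-neighborhood of the union of all paths other than $X^i$, and put
\[
T_s=\sum_i\int_0^tV^*(X^i_r)^2\Big(\frac{s^2}{w^2}+1_{E_{i,s}}(X^i_r)\Big)dr .
\]
If $x$ is within $s$ of $p_{i,s,j}$, then
\[
|\phi_{i,s,j}-\phi_{i,2s,j'}|\leq CV^*(x)\big(s/w+1_{E_{i,s}}(x)\big).
\]
Indeed, when both triples are free this is the mean value inequality, and otherwise either $s=w$ or $x\in E_{i,s}$. By (P1), $X^i$ spends a time at least $cs/U$ at such points $x$. Therefore
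\[
\sum_{i,j,j'}|\phi_{i,s,j}-\phi_{i,2s,j'}|^2\leq C(U/s)\,T_s .
\]
By bounded overlap, $\|h_s\|_2^2\leq Cs^d(U/s)T_s$ and $\|\nabla^dh_s\|_2^2\leq Cs^{-d}(U/s)T_s$. Interpolation and \eref{cm} give $\|h_s\|_{\cH}^2\leq CUs^{-1-2H}T_s$.

In the same way, \eref{tele} shows that the remaining terms in \eref{defI} add up to at most $CT_\eta/\kappa\leq CU\eta^{-1-2H}T_\eta$. Thus on $\cG$
\begin{equation}\label{sqrtI}
\sqrt I\leq C\sum_{\eta\leq s\leq w}\big(Us^{-1-2H}T_s\big)^{1/2}.
\end{equation}

\emph{Expectation.} By (P1), a quiet test particle that comes within $C_3s$ of a point $x\in B(4)$ spends a time $cs/U$ in a ball of volume $Cs^d$. This has probability at most $C\ell s^{d-1}$. The probability that it happens for some particle other than $X^i$ is at most $Ck\ell s^{d-1}\leq C(s/w)^{d-1}$.

As for the guides, by \eref{cover}, (P1) and (P2), their $C_3s$-neighborhoods fill a fraction at most $CM(s/w)^{d-1}$ of each $w$-cube on $\cG$. Now $X^i_r$ is uniform and independent of the other paths, and $V^*$ is determined by the guides and constant on $w$-cubes. Since $d-1\geq2$, \eref{vstar} gives
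\[
\E[T_s1_{\cG}]\leq CMk\,\frac{s^2}{w^2}\,\frac{\sigma^2}t\,\E S .
\]
Insert this in \eref{sqrtI} and use Minkowski's inequality. Because $H<1/2$, the sum of $s^{1/2-H}$ is dominated by $s=w$. We conclude that
\[
\E[I1_{\cG}]\leq CMk\,\E S\;\frac{U\sigma^2}{t\,w^{1+2H}}=CMk\,\E S\;K^{2-\vartheta}\,\frac{\sigma^2}{w^2}\leq CMK^{-2\beta}\,k\,\E S ,
\]
which is the lemma.

\subsection{Control of the stagnant regions: proof of Proposition \ref{pslow}}\label{sstag}
The zero set of $u$ is expected to have dimension $d(1-H)$, which is $2$ for the Kolmogorov flow, so its size alone does not prevent it from separating space. We show instead that it contains no long planar curve. A statement of a similar kind for the vector-valued free field was proved, by different means, in \cite{AGS}.

We use two observations. First, if $h_j\in\cH$ and $\sum_j\|h_j\|_{\cH}^2\leq1$, then a comparison of covariances shows that $u$ has the law of
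\begin{equation}\label{split}
u'+\sum_j\xi_jh_j,
\end{equation}
where the $\xi_j$ are independent standard Gaussian variables, independent of $u'$. Second, let $\Phi$ be a fixed smooth divergence-free field and suppose $0\notin B(x,2\rho)$. Cutting off a stream matrix of $\Phi$ and using \eref{cm}, we see that $\rho^H\Phi((\cdot-x)/\rho)$ agrees on $B(x,\rho)$ with an element of $\cH$ of bounded norm supported in $B(x,2\rho)$.

We may assume $\epsilon<H$, and it suffices to treat one cube $Q$. Put $\epsilon_1=\epsilon/3$ and $\delta=r^{1+2\epsilon_1/H}$. We work on the event \eref{holder} with $w=r^2$, and write $L=L_{r^2}$. Below, $n$ is an arbitrary fixed integer.

\subsubsection{Slow points have small volume}
Call $x$ \emph{slow} if $|u(x)|<r^{H+\epsilon_1}$, and let $c_2=c_1/(d+1)$. We claim that w.o.p. the slow points fill less than a fraction $c_2$ of $3Q$.

Suppose that they fill at least this fraction. For $\rho=c(n)r$, a fraction at least $(c_2/2)^n$ of the $n$-tuples in $3Q$ then consists of slow points at distance more than $4\rho$ from each other and from the origin. Apply \eref{split} with one bump, for a constant $\Phi$, around each point of such a separated tuple. It shows that all $n$ points are slow with probability at most $C_nr^{n\epsilon_1}$. The claim follows from Markov's inequality, since $n$ is arbitrary.

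\subsubsection{There is no slow curve}
We claim that w.o.p. no coordinate $2$-plane contains a path in $5Q$, of diameter at least $\delta$, on which $|u|\leq2r^{H+\epsilon}$.

We may take the diameter equal to $\delta$. By \eref{holder} we may also move the plane so that its fixed coordinates lie in $r^2\Z$, at the price of the bound $|u|\leq3r^{H+\epsilon}$. The path contains $n+1$ points at mutual distances at least $\delta/n$. Discard the one nearest to the origin, and put $\rho=\delta/(100n)$. Each remaining point lies in a square of the $\rho$-grid of the plane. The path must cross, in the short direction, one of the four $\rho\times3\rho$ rectangles surrounding that square.

We obtain $n$ crossed rectangles, contained in balls of radius $2\rho$ whose doubles are disjoint and avoid the origin. There are at most $C_nr^{-C}$ such configurations, with the exponent $C$ independent of $n$. So it is enough to show that a given configuration occurs with probability at most $C_nr^{n\epsilon_1/3}$.

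Rescale one rectangle to $[0,1]\times[0,3]$, dividing velocities by $\rho^H$. The bound on the speed becomes $\varsigma=3r^{H+\epsilon}\rho^{-H}=C_nr^{\epsilon_1}$, and \eref{holder} implies
\begin{equation}\label{holder2}
|u(x)-u(x')|\leq L|x-x'|^H+\varsigma .
\end{equation}
Let $m=\lceil2/H\rceil$, and choose smooth functions $\theta_1,\dots,\theta_m$ with $\theta_i(j/(m+1))=\delta_{ij}$. By \eref{split} we may write the field on the rectangle as
\[
u_\xi=u'+c_n\Big(\xi_0\,e_1+\sum_{i=1}^m\xi_i\,\theta_i(x_1)\,e_2\Big),
\]
with independent vectors $\xi\in\R^{m+1}$ for the $n$ rectangles. Fix $u'$. Let $\mathcal Y$ be the set of $\xi$ for which $u_\xi$ satisfies \eref{holder2} on the rectangle, and $|u_\xi|\leq\varsigma$ on some simple arc $\Gamma_\xi$ joining the sides $x_1=0$ and $x_1=1$.

Consider $n'\geq2$ elements of $\mathcal Y$, any two of which satisfy
\begin{equation}\label{separ}
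c_n|\xi_0-\xi_0'|>2\varsigma\qquad\text{and}\qquad c_n\max_{i\geq1}|\xi_i-\xi_i'|>\varsigma^{1/m}.
\end{equation}
By the first condition their arcs are disjoint, hence ordered from bottom to top. On each of the $m$ lines $x_1=i/(m+1)$, the lowest points of the arcs appear in this same order. Summing over the lines, we find two consecutive arcs $\Gamma_\xi,\Gamma_{\xi'}$ whose lowest points are within $3m/(n'-1)$ of each other on every line. Comparing $u_\xi$ and $u_{\xi'}$ at these points and using \eref{holder2} gives
\[
\varsigma^{1/m}\leq3\varsigma+L\big(3m/(n'-1)\big)^H .
\]
Hence $n'\leq CL^{1/H}\varsigma^{-1/2}$ for small $r$.

Take a maximal family satisfying \eref{separ}. Every element of $\mathcal Y$ violates one of the two conditions with respect to some member of the family. For a given member this has Gaussian probability at most $C_n\varsigma$. So $\mathcal Y$ has probability at most $C_nL^{1/H}\varsigma^{1/2}\leq C_nr^{\epsilon_1/3}$. The $n$ rectangles are independent given $u'$, and the claim follows.

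\subsubsection{Conclusion}
Let $x,x'\in3Q$ be points that are not slow and differ in only one coordinate. Let $P$ be the square cut from the closure of $4Q$ by a coordinate $2$-plane through them, and let $\mathcal Z=P\cap\{|u|\leq r^{H+\epsilon}\}$. By \eref{holder}, both points are at distance more than $2\delta$ from $\mathcal Z$.

Suppose that $\mathcal Z$ separates $x$ from $x'$ in $P$. By the Phragm\'en--Brouwer property of the square, some connected component of $\mathcal Z$ does so. This component has diameter greater than $\delta$, since otherwise one could go around a small disc containing it. A small neighborhood of it then contains a path of the kind just excluded. Therefore $x$ and $x'$ belong to the same component of $5Q\cap\{|u|>r^{H+\epsilon}\}$.

Finally, choose $x$ and $x'$ independently and uniformly in $3Q$, and pass from one to the other by changing one coordinate at a time. Each of the $d+1$ points so obtained is uniform. With probability at least $1-(d+1)c_2=1-c_1$ none of them is slow, and then $x$ and $x'$ are in the same component. So some component covers a fraction at least $1-c_1$ of $3Q$. This proves Proposition \ref{pslow} and completes the proof of Theorem \ref{tiso}.

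\end{document}
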